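\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Refuting random formulas with shallow proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many clauses must a random formula on $n$ variables have before it admits a
short bounded-depth Frege refutation? Spectral methods refute random $k$-CNF
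formulas with about $n^{k/2}$ clauses, but they rely on counting, and Frege
proofs based on them have used threshold gates. In bounded depth,
quasi-polynomial refutations were known only from about $n^{k-1}$ clauses
onwards. M\"uller and Tzameret conjectured that weaker systems suffice, at a
quasi-polynomial cost. We show that depth two is enough to match the spectral
methods.

\paragraph{For CNF formulas:} For fixed $k\ge3$ and $c\ge0$, a random $k$-CNF
formula with $n^{k/2}/\lg^c n$ clauses has, with high probability, a
$\Res(\polylog\, n)$ refutation of size $2^{\polylog\, n}$. For $k=3$, this lowers
the exponent of the number of clauses from $2$ to $3/2$.

\paragraph{In general:}
\begin{enumerate}
\item[(a)] If a predicate supports no $t$-wise uniform distribution, then
$n^{t/2+\delta}$ random constraints have bounded-depth Frege refutations of size
$n^{O(\lg^\gamma n)}$, for every $\gamma>0$. The same holds for the claim that a
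random string is in the range of a given $t$-probe map with $n^{t/2+\delta}$
outputs.
\item[(b)] Constant-degree Sherali--Adams strongly refutes random $k$-ary
constraint systems with $n^{k/2+\delta}$ constraints. For odd $k$, this improves
the bound $n^{\lceil k/2\rceil+\delta}$ of O'Donnell and Schramm.
\end{enumerate}
In all these results only the signs need to be random; an adversary may choose
the variables in each constraint.
\end{abstract}

\section{Introduction}

A random $k$-CNF formula with $n$ variables and $m\gg n$ clauses is almost surely
unsatisfiable. We ask how large $m$ must be for this fact to have a short and
simple proof. There are two standard ways to find such a proof. (Throughout,
$\lg$ denotes the binary logarithm and $n$ is large.)
\begin{description}
\item[Backtracking:] Branch on variables until unit propagation gives a
contradiction. Beame, Karp, Pitassi and Saks~\cite{BKPS} showed that this yields
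polynomial-size resolution refutations for $m=\Omega(n^{k-1}/\lg^{k-2}n)$. For
$k=3$ and $m=n^{2-\eps}$, every backtracking search takes exponential
time~\cite{BG}.
\item[Eigenvalues:] Bound the number of satisfiable clauses by the norm of a
matrix built from the formula. This works from about $n^{k/2}$ clauses
onwards~\cite{FGK,FO,AOW}, and no efficient algorithm is known that does
polynomially better. The proof uses linear algebra and exact counting.
\end{description}
Bounded-depth Frege systems lie above resolution, but they cannot count exactly.
We show that they nevertheless do as well as the second method.

\begin{definition}[Proof systems]
A \emph{term} is a conjunction of literals, and an $r$-DNF is a disjunction of
terms with at most $r$ literals each. A $\Res(r)$ refutation of a CNF formula $F$
is a sequence of $r$-DNFs that ends in the empty disjunction. Each line is a
clause of $F$, is an axiom $x\vee\neg x$, or follows from earlier lines by one of
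the rules
\[
\frac{A}{A\vee A'}\qquad
\frac{A\vee T\quad A\vee T'}{A\vee(T\wedge T')}\qquad
\frac{A\vee T\quad A\vee\neg T}{A}.
\]
Here $T$ and $T'$ are terms, and $\neg T$ is written as a clause. Size is the
number of symbols. $\Res(1)$ is resolution, and $\Res(r)$ is a fragment of
depth-two Frege.
\end{definition}

\begin{definition}[Semirandom formulas]\label{def:semi}
The variables $x_1,\dots,x_n$ take values in $\{\pm1\}$. Let $S_1,\dots,S_m$ be
arbitrary $k$-tuples of distinct variables. For $i\in[m]$ and $j\in[k]$, let
$u_{i,j}$ be the $j$-th variable of $S_i$ multiplied by an independent uniform
sign, and put $u_i=(u_{i,1},\dots,u_{i,k})$. The \emph{semirandom formula} for a
predicate $\Pi\subseteq\{\pm1\}^k$ asserts that $u_i\in\Pi$ for all $i$. It has one
clause for each $i$ and each forbidden value of $u_i$. If the only forbidden
value is $(1,\dots,1)$, we obtain a \emph{semirandom $k$-CNF formula}.
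\end{definition}

\begin{remark}
Choosing the tuples at random as well gives the usual random formulas, so all our
bounds apply to those.
\end{remark}

M\"uller and Tzameret~\cite{MT} formalized the witnesses of Feige, Kim and
Ofek~\cite{FKO}, and obtained polynomial-size refutations of random $3$-CNF
formulas with $\Omega(n^{1.4})$ clauses in $\mathrm{TC}^0$-Frege, that is, with
threshold gates. They write:
\begin{quote}
We conjecture that random 3CNF upper bounds similar to [ours] could be achieved
even for systems weaker than $\mathrm{TC}^0$-Frege on the expense of at most a
quasipolynomial increase in the size of proofs.
\end{quote}
A general simulation~\cite{FPS} turns their proofs into depth-$d$ proofs of size
$\exp(n^{O(1/d)})$. To our knowledge, the only quasi-polynomial refutations known
in bounded depth were those found by backtracking, which needs
$n^{k-1}/\polylog\,n$ clauses. We prove the following.

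\begin{theorem}[Result 1]\label{thm:cnf}
For every $k\ge3$ and $c\ge0$ there is a constant $C$ such that a semirandom
$k$-CNF formula with $m\ge n^{k/2}/\lg^cn$ clauses has, with probability $1-o(1)$,
a $\Res(\lg^Cn)$ refutation of size at most $2^{\lg^Cn}$.
\end{theorem}

For $k=3$ this gives quasi-polynomial refutations in depth two with $n^{3/2}$
clauses. At that density backtracking needs size $\exp(n^{1/2-o(1)})$~\cite{BG}.
We do not reach the density $n^{1.4}$ of~\cite{MT}. With slightly more
constraints, the method covers other problems and comes closer to polynomial
size.

\begin{theorem}[Result 2]\label{thm:general}
Fix $t\ge2$ and $\delta,\gamma>0$, and let $m\ge n^{t/2+\delta}$. Let $F$ be one of
the following.
\begin{enumerate}
\item[(a)] A semirandom formula with $m$ constraints, for a fixed predicate that
supports no $t$-wise uniform distribution.
\item[(b)] The formula asserting $G(x)=y$. Here each output of
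$G:\{\pm1\}^n\to\{\pm1\}^m$ is computed by an arbitrary decision tree of depth at
most $t$, the string $y$ is uniformly random, and $F$ has one clause excluding each
path to a wrong leaf.
\end{enumerate}
With probability $1-o(1)$, $F$ has a $\Res(\polylog\,n)$ refutation of size
$2^{\polylog\,n}$, and a constant-depth Frege refutation of size
$n^{O(\lg^\gamma n)}$.
\end{theorem}

The predicate of $k$-SAT satisfies (a) with $t=k$. Part (b) limits the stretch of
any local generator that is hard for bounded-depth Frege.

Our proofs pass through the Sherali--Adams hierarchy of linear programs. For us,
a function has a \emph{degree-$q$ Sherali--Adams proof} of nonnegativity if it is a
sum of nonnegative functions of at most $q$ variables each. O'Donnell and
Schramm~\cite{OS} showed that constant degree suffices to strongly refute random
$k$-ary constraint systems with $n^{\lceil k/2\rceil+\delta}$ constraints. For
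$k=3$ this is more than backtracking needs for 3-SAT. We remove the ceiling.

\begin{theorem}[Result 3]\label{thm:sa}
Fix $k\ge2$, $\delta,\eps>0$ and $f:\{\pm1\}^k\to[0,1]$. Let
$m\ge n^{k/2+\delta}$, and let $u_1,\dots,u_m$ be as in Definition~\ref{def:semi}.
With probability $1-o(1)$, the inequality $\frac1m\sum_if(u_i)\le\E[f]+\eps$ has a
Sherali--Adams proof of constant degree.
\end{theorem}

\paragraph{What is borrowed and what is new:}
We start from the two-probe lower bound of Garg and Radhakrishnan~\cite{GR} for
set membership. They merge two queries that first probe the same location into a
\emph{pseudo-edge}, from which that location has disappeared. If there are many
pseudo-edges then they form short cycles, and a value forced along a cycle leads
to a contradiction. The argument is local, which is what a shallow proof needs. We
form pseudo-edges from constraints that share a variable, and keep a part of the
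resulting graph that is dense at every vertex.

One cycle is not enough here, because a constraint forces a value only on
average. We therefore replace forcing along an edge by a local inequality saying
that a bias on walks of length $\ell$ forces a bias on walks of length $2\ell$.
After a constant number of doublings, walks with the same ends close into cycles,
and their signs cancel. The resulting contradiction is an identity with a large
margin. Such an identity describes a map from many pigeons into far fewer holes,
and bounded-depth proofs can refute the existence of that map.

Several of the ingredients have appeared before. Pairing clauses that share a
variable goes back to Friedman, Goerdt and Krivelevich~\cite{FGK}, and Naor and
Verstra\"ete~\cite{NV} found even covers as cycles in such graphs. Treating
constraints with large overlaps separately is standard in semirandom
refutation~\cite{AGK,GKM}. Our doubling argument is a variant of the tree-indexed
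walks of O'Donnell and Schramm~\cite{OS}. The passage from clauses to parities and
even covers is due to Feige~\cite{Feige} and Feige, Kim and Ofek~\cite{FKO}.
Reading a Sherali--Adams proof as a matching of monomials follows G\"o\"os et
al.~\cite{GHJ}, and approximate counting through the weak pigeonhole principle
follows~\cite{PWW,Jer}. What is new is that the refutation at density $n^{k/2}$,
for odd $k$ too, can be made local and given a large margin, and that it then
fits in depth two.

\subsection{Other related work}

Resolution needs exponential size for random $3$-CNF formulas with
$n^{3/2-\eps}$ clauses~\cite{CS,BW,Ben}. For sparser formulas there are lower
bounds in $\Res(r)$ for small $r$~\cite{SBI,Ale}, and recently, for clauses of
logarithmic width, in depth-two Frege with modular gates~\cite{Con}.
Theorem~\ref{thm:cnf} shows that exponential lower bounds for $\Res(\polylog\,n)$
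cannot extend to $n^{k/2}$ clauses.

The exponent $k/2$ is the limit of our method. With $n^{k/2-\eps}$ random clauses,
even sum-of-squares proofs need degree $n^{\Omega(1)}$~\cite{KMOW}. The reductions
to parities in Section~\ref{sec:general} are known: see~\cite{AOW} for predicates,
and~\cite{KPI,GLY} for decision trees.

\section{CNF formulas: Proof of Theorem~\ref{thm:cnf}}

For a tuple $S$ of variables, $x_S$ denotes their product. We identify a real
function on $\{\pm1\}^n$ with its multilinear expansion, and write $\|P\|$ for the
sum of the absolute values of the coefficients of $P$. Note that
$\|PQ\|\le\|P\|\,\|Q\|$.

\begin{definition}[Certificate]
A \emph{$(q,B)$-certificate} for $Q$ over a CNF formula $F$ is an identity
$Q=\sum_jP_j$ with the following properties.
\begin{enumerate}
\item[(C1)] Each \emph{part} $P_j$ depends only on a set $W_j$ of at most $q$
variables.
\item[(C2)] $P_j\ge0$ on every assignment to $W_j$ that falsifies no clause of $F$.
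\item[(C3)] $\sum_j\|P_j\|\le B$.
\end{enumerate}
When $F$ is not mentioned, it is the empty formula.
\end{definition}

Certificates can be added and multiplied by nonnegative numbers. If
$E=\sum_Sc_Sx_S$ has degree at most $q$ and $\|E\|\le\theta$, then
\begin{equation}\label{eq:trivial}
\theta-E=(\theta-\|E\|)+\sum_S(|c_S|-c_Sx_S)
\end{equation}
is a $(q,2\theta)$-certificate.

An \emph{even cover} of tuples $S_1,\dots,S_m$ is a nonempty set $K\subseteq[m]$
with $\prod_{i\in K}x_{S_i}\equiv1$. The theorem rests on three lemmas.

\begin{lemma}[Parities]\label{lm:xor}
For every $t\ge2$ and $\delta>0$ there is a constant $C$ for which the following
holds. Let $S_1,\dots,S_m$ be tuples of at most $t$ variables each, with
$m\ge n^{t/2+\delta}$. Let $\chi_i=b_ix_{S_i}$, where the $b_i$ are independent
uniform signs. With probability at least $1-1/n$, for every
$\eps\in[n^{-1/C},1/2]$, the function $\eps-\avg_i\chi_i$ has an
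$(\eps^{-C},\eps^{-C})$-certificate.
\end{lemma}

\begin{lemma}[Even covers]\label{lm:cover}
For every $k\ge3$ there is a constant $C$ such that any $Cn^{k/2}\lg^3n$ tuples of
length $k$ have an even cover of size at most $C\lg n$.
\end{lemma}

\begin{lemma}[Simulation]\label{lm:sim}
Suppose that the constant $-1$ has a $(q,B)$-certificate over a formula $F$ on $n$
variables.
\begin{enumerate}
\item[(a)] If $q,B\le\polylog\,n$, then $F$ has a $\Res(\polylog\,n)$ refutation of
size $2^{\polylog\,n}$.
\item[(b)] If $q,B=O(1)$, then for every $\gamma>0$, $F$ has a constant-depth Frege
refutation of size $n^{O(\lg^\gamma n)}$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lm:cover} is enough for the theorem when $m\ge2Cn^{k/2}\lg^3n$. To save
the remaining logarithmic factors we use a special case of the hypergraph Moore
bound.

\begin{proposition}[Guruswami, Kothari and Manohar~\cite{GKM}; Hsieh, Kothari and
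Mohanty~\cite{HKM}]\label{prop:moore}
For every $k\ge3$ and $c\ge0$ there is a $c'$ such that, for large $n$, every
$k$-uniform hypergraph with $n$ vertices and at least $n^{k/2}/\lg^cn$ edges has an
even cover of size at most $\lg^{c'}n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cnf}]
For $J\subseteq[k]$, let $u_{i,J}=\prod_{j\in J}u_{i,j}$. For each fixed nonempty
$J$, the monomials $u_{1,J},\dots,u_{m,J}$ have independent uniform signs.

Any $m/2$ of the tuples have an even cover of size at most some
$r=\polylog\,n$. This follows from Proposition~\ref{prop:moore}, since two tuples
on the same variables already form an even cover. Removing covers one at a time,
we get at least $m/(2r)$ disjoint ones, chosen without looking at the signs.

For a cover $K$, the product $\prod_{i\in K}u_{i,[k]}$ is a constant. Call $K$
\emph{good} if this constant differs from $(-1)^{|K|}$. In that case no assignment
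makes every $u_{i,[k]}$ with $i\in K$ equal to $-1$, so
\begin{equation}\label{eq:good}
\sum_{i\in K}(1+u_{i,[k]})-2\ge0 .
\end{equation}
The covers are good independently, each with probability $1/2$. By the Chernoff
bound, with probability $1-o(1)$ the number $s$ of good covers is at least
$m/(8r)$.

Let $\eps=1/(2^{k+3}r)$. We add up the following certificates.
\begin{enumerate}
\item[(i)] For each $J$ with $0<|J|<k$, a certificate for $\eps+\avg_iu_{i,J}$.
With probability $1-o(1)$, Lemma~\ref{lm:xor} supplies all of these, with
polylogarithmic parameters. (Take $t=k-1$, $\delta=1/4$ and $\chi_i=-u_{i,J}$.)
\item[(ii)] For each $i$, the part
$-\frac1m\sum_{J\subseteq[k]}u_{i,J}=-\frac1m\prod_j(1+u_{i,j})$. It vanishes unless
the $i$-th clause is falsified.
\item[(iii)] For each good cover, $1/m$ times the left side of~\eqref{eq:good}.
For each $i$ that lies in no good cover, the part $(1+u_{i,[k]})/m$.
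\end{enumerate}
The parts in (ii) and (iii) depend on at most $kr$ variables each, and have total
norm at most $2^k+4$. All nonconstant terms cancel, and the sum is
\[
(2^k-2)\eps-\frac{2s}{m}\le\frac1{8r}-\frac1{4r}=-\frac1{8r}.
\]
Multiplying by a positive number that is at most $8r$, we obtain a certificate for
$-1$ over the formula with $q,B\le\polylog\,n$. Now apply Lemma~\ref{lm:sim}(a).
\end{proof}

\section{Pseudo-graphs: Proofs of Lemmas~\ref{lm:xor} and~\ref{lm:cover}}

We pad the tuples with a dummy variable $x_0=1$, so that each has length exactly
$t\ge2$. Let $\nu=n+1$. Entries of a tuple may repeat.

\begin{definition}[Pseudo-graph]
A \emph{pseudo-graph} for $S_1,\dots,S_m$ is a bipartite multigraph with at least one
edge and no isolated vertices. The vertices on each side are distinct tuples of a
common length at most $t$, so there are at most $2\nu^t$ vertices. Each edge
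$e=\{y,z\}$ has a label $Z_e\subseteq[m]$ of size $1$ or $2$, such that
\[\prod_{i\in Z_e}x_{S_i}=x_yx_z .\]
The pseudo-graph is \emph{$D$-spread} if, for every vertex $y$ and every $i\in[m]$,
at most a $1/D$ fraction of the edges at $y$ have $i$ in their label.
\end{definition}

\subsection{Pairing}

\begin{lemma}\label{lm:pair}
Let $D\ge4$ and $m\ge\nu^{t/2}D^3$. Then $[m]$ can be partitioned into sets
$I_0,I_1,I_2,I_3$, some possibly empty, as follows.
\begin{enumerate}
\item[(i)] $|I_0|\le3m/D$.
\item[(ii)] Each of $I_1$ and $I_2$, if nonempty, is the edge set of a $D$-spread
pseudo-graph in which the edge $i$ has label $\{i\}$.
\item[(iii)] If $I_3$ is nonempty, it is divided into blocks of equal size. All but a
$2/D$ fraction of the ordered pairs $(i,i')$ from a common block form the edge set
of a $D$-spread pseudo-graph, in which the edge $(i,i')$ has label $\{i,i'\}$.
\end{enumerate}
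\end{lemma}

\begin{proof}
To \emph{peel} a graph at level $d$ is to repeatedly delete a vertex of degree less
than $d$, together with its edges, until no such vertex is left.

Suppose that $t=2a$. Let the edge $i$ join the two halves of $S_i$, and peel at
level $D$. The surviving edges form $I_1$. Each index lies on only one edge, so the
graph is $D$-spread. The deleted edges form $I_0$, and there are at most
$2\nu^aD\le m/D$ of them.

Now suppose that $t=2a+1$, with $a\ge1$. Write $S_i=(v_i,L_i,R_i)$, where $L_i$ and
$R_i$ have length $a$, and call $v_i$ the \emph{color} of $i$. Let the edge $i$ join
$(v_i,L_i)$ on the left to $R_i$ on the right, and peel at level $D$. The surviving
edges form $I_1$. The edges deleted with a right vertex, at most $\nu^aD$ in all,
go to $I_0$. Among the edges deleted with a left vertex, each value of $(v_i,L_i)$
occurs fewer than $D$ times. Treat these edges in the same way with $L$ and $R$
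exchanged. This gives $I_2$, and adds at most $\nu^aD$ indices to $I_0$. So far
$|I_0|\le m/D$. Among the indices that remain,
\begin{equation}\label{eq:codegree}
\text{each value of $(v_i,L_i)$, and each value of $(v_i,R_i)$, occurs fewer than
$D$ times.}
\end{equation}

Let $h=\lceil m/(\nu D)\rceil$, and note that $h\ge D$. Cut the remaining indices of
each color into blocks of size $h$. At most $\nu(h-1)\le m/D$ indices are left over,
and they go to $I_0$. If the blocks contain fewer than $m/D$ indices in all, these
go to $I_0$ too, and we are done. Otherwise they form $I_3$. The number of ordered
pairs from a common block is then
\[|I_3|\,h\ge\frac{m^2}{\nu D^2}\ge\nu^{2a}D^4 .\]

For each such pair with $i\ne i'$, we add a pseudo-edge joining $(L_i,L_{i'})$ to
$(R_i,R_{i'})$. The common color cancels in $x_{S_i}x_{S_{i'}}$, so $\{i,i'\}$ is a
valid label. By~\eqref{eq:codegree}, at each vertex any given index occurs in fewer
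than $2D$ labels. Peeling at level $2D^2$ therefore leaves a $D$-spread graph. The
peeling deletes at most $4\nu^{2a}D^2$ edges, which is at most a $4/D^2\le1/D$
fraction of the pairs. The pairs with $i=i'$ make up a fraction $1/h\le1/D$.
\end{proof}

\subsection{Walks and cycles}

A \emph{random walk} in a pseudo-graph starts at a vertex chosen with probability
proportional to its degree, and at each step takes a uniformly chosen incident edge.
For a walk $W$, let $Z(W)$ be the set of indices that occur an odd number of times in
the labels of its steps. If $W$ goes from $y$ to $z$, then
\begin{equation}\label{eq:telescope}
\prod_{i\in Z(W)}x_{S_i}=x_yx_z .
\end{equation}

\begin{lemma}\label{lm:walk}
Let $W$ be a random walk of length $\ell\le D/4$ in a $D$-spread pseudo-graph. For
every $Z\subseteq[m]$, we have $\Pr[Z(W)=Z]\le(32\ell/D)^{\ell/3}$.
\end{lemma}

\begin{proof}
We may assume that $|Z|\le2\ell$. Call a step \emph{old} if its label meets $Z$ or
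the label of an earlier step, and \emph{new} otherwise. At most $4\ell$ indices can
make a step old. So each step is old with probability at most $4\ell/D$, whatever
the earlier steps were.

Suppose that $Z(W)=Z$. Each new step introduces an index outside $Z$. That index must
occur again, in a later step, which is then old. Different new steps introduce
different indices, and a label has at most two indices. Hence there are at most twice
as many new steps as old ones, and at least $\ell/3$ steps are old. A union bound over
the set of old steps gives $2^\ell(4\ell/D)^{\ell/3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:cover}]
Take $t=k$, $\ell=\lceil2\lg(2\nu^k)\rceil+1$ and $D=256\ell$. Given
$m\ge\nu^{k/2}D^3$ tuples, Lemma~\ref{lm:pair} provides a $D$-spread pseudo-graph,
because $|I_0|<m$. Some pair $(y,z)$ is the pair of ends of a random walk of length
$\ell$ with probability at least $(2\nu^k)^{-2}>2^{-\ell}$. By Lemma~\ref{lm:walk},
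each value of $Z(W)$ has probability at most $2^{-\ell}$. So there are two walks $W$
and $W'$ from $y$ to $z$ with $Z(W)\ne Z(W')$. By~\eqref{eq:telescope}, the symmetric
difference of these two sets is an even cover. Its size is at most $4\ell$.
\end{proof}

\subsection{Forcing on average}

Consider the following experiment. A random \emph{key} is drawn, and then signed
monomials $\chi,\chi'$ of degree at most $a$ are drawn independently from a
distribution that depends on the key. Put $A=\E[\chi]$ and $A'=\E[\chi\chi']$. These
expectations are over the experiment, so $A$ and $A'$ are polynomials in $x$.

\begin{lemma}[Doubling]\label{lm:double}
Let $0<\eps\le1$. If $\eps^2/4-A'$ has a $(q,B)$-certificate, then $\eps-A$ has a
$\big(q+5a/\eps^2,\,(B+5)/\eps\big)$-certificate.
\end{lemma}

\begin{proof}
Let $\eta=\eps/2$ and $g=\lceil1/\eta^2\rceil\le5/\eps^2$. Draw a key, and then $g$
independent monomials $\chi^{(1)},\dots,\chi^{(g)}$ for that key. The function
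$(\eta-\avg_j\chi^{(j)})^2$ is nonnegative, depends on at most $ga$ variables, and has
norm at most $4$. Its expectation
\[Q=\eta^2-2\eta A+\tfrac1g+\big(1-\tfrac1g\big)A'\]
therefore has a $(ga,4)$-certificate. We have
\[\eps(\eps-A)=Q+\big(1-\tfrac1g\big)(\eta^2-A')+c_0,
\qquad c_0=3\eta^2-\tfrac1g-\big(1-\tfrac1g\big)\eta^2 .\]
Since $0\le c_0\le1$, dividing by $\eps$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:xor}]
Apply Lemma~\ref{lm:pair} with $D=n^{\delta/4}$. The partition and its pseudo-graphs,
of which there are at most three, do not depend on the signs. Let $\Gamma$ be one of
these pseudo-graphs. For a walk $W$ from $y$ to $z$, let
\[\chi_W=\prod_{i\in Z(W)}\chi_i=b_{Z(W)}\,x_yx_z,\qquad
\text{where } b_Z=\prod_{i\in Z}b_i .\]
This is a signed monomial of degree at most $2t$. Let $A_\ell=\E[\chi_W]$, where $W$
is a random walk of length $\ell$ in $\Gamma$. The first edge of a random walk is
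uniform, so $A_1$ is the average of $\prod_{i\in Z_e}\chi_i$ over the edges $e$ of
$\Gamma$.

\paragraph{Long walks cancel.}
Fix a constant $\ell=2^p\ge12(2t+9)/\delta$. By Lemma~\ref{lm:walk}, each value of
$Z(W)$ has probability at most $\rho=\nu^{-2t}n^{-8}$. Let $\pi_{yz}$ be the
probability that $W$ goes from $y$ to $z$. Let $\pi_{yzZ}\le\rho$ be the probability
that it does so and has $Z(W)=Z$. Then
\[A_\ell=\sum_{y,z}c_{yz}\,x_yx_z,\qquad\text{where } c_{yz}=\sum_Z\pi_{yzZ}\,b_Z .\]
The $b_Z$ are orthonormal as functions of the signs, so
$\E_b[c_{yz}^2]=\sum_Z\pi_{yzZ}^2\le\rho\,\pi_{yz}$. Using Cauchy--Schwarz twice,
\[\E_b\|A_\ell\|\le\sqrt\rho\,\sum_{y,z}\sqrt{\pi_{yz}}\le\sqrt\rho\cdot2\nu^t=2n^{-4}.\]
By Markov's inequality, with probability at least $1-1/n$ we have
$\|A_\ell\|\le1/n$ in each of the pseudo-graphs. Assume from now on that this is so.

\paragraph{From long walks to edges.}
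Let $\theta_0=\eps^2/32$ and $\theta_{j+1}=\theta_j^2/4$. Since $p$ is constant and
$\eps\le1/2$, we have $\theta_p\ge\eps^{O(1)}$. If $C$ is large enough, then
$\eps\ge n^{-1/C}$ implies $\theta_p\ge1/n$ and $2/D\le\theta_0$.
By~\eqref{eq:trivial}, $\theta_p-A_\ell$ has a $(2t,2)$-certificate.

Take the starting vertex of a random walk as the key, and draw two independent walks
of length $2^j$ from it. The random walk is stationary and reversible. So the reverse
of the first walk, followed by the second, is a random walk of length $2^{j+1}$. Thus
Lemma~\ref{lm:double} applies with $A=A_{2^j}$ and $A'=A_{2^{j+1}}$. Using it for
$j=p-1,\dots,0$, we get a certificate for $\theta_0-A_1$ with both parameters at most
$\eps^{-O(1)}$.

\paragraph{From edges to constraints.}
For $I=I_1$ or $I=I_2$, the polynomial $A_1$ is $\avg_{i\in I}\chi_i$. So we have a
certificate for $\eps/2-\avg_{i\in I}\chi_i$.

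For $I_3$, take a uniform block as the key, and draw $\chi_i$ for a uniform $i$ in
that block. Then $A=\avg_{i\in I_3}\chi_i$. By Lemma~\ref{lm:pair}(iii),
$A'=\beta A_1+E$, where $0\le\beta\le1$, and $E$ has degree at most $2t$ and norm at
most $2/D\le\theta_0$. The identity
\[\frac{\eps^2}{16}-A'=\beta(\theta_0-A_1)+(\theta_0-E)+(1-\beta)\theta_0,\]
together with~\eqref{eq:trivial}, gives a certificate for $\eps^2/16-A'$. One more
use of Lemma~\ref{lm:double} gives a certificate for $\eps/2-\avg_{i\in I_3}\chi_i$.

Finally, $E_0=\frac1m\sum_{i\in I_0}\chi_i$ has norm at most $3/D\le\eps/2$, so
\eqref{eq:trivial} certifies $\eps/2-E_0$. Add this to the certificates for the
nonempty sets among $I_1,I_2,I_3$, taken with weights $|I_j|/m$, and add the constant
$\eps|I_0|/(2m)$. The result is a certificate for $\eps-\avg_i\chi_i$, with both
parameters at most $\eps^{-O(1)}$.
\end{proof}

\section{From certificates to proofs: Proof of Lemma~\ref{lm:sim}}

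The formula $\PHP^{2N}_N$ has variables $z_{p,h}$ for $p\in[2N]$ and $h\in[N]$. Its
clauses are $\bigvee_hz_{p,h}$ for each $p$, and $\neg z_{p,h}\vee\neg z_{p',h}$ for
each $h$ and all $p\ne p'$. We use two known upper bounds for it.

\begin{proposition}\label{prop:php}
\begin{enumerate}
\item[(a)] \textup{(Maciel, Pitassi and Woods~\cite{MPW})} $\PHP^{2N}_N$ has a
$\Res(\polylog\,N)$ refutation of size $2^{\polylog\,N}$.
\item[(b)] \textup{(Atserias~\cite{Ats})} For every fixed $d\ge1$, $\PHP^{2N}_N$ has a
Frege refutation of depth $O(d)$ and size $N^{O(d\lg^{2/d}N)}$.
\end{enumerate}
\end{proposition}

\begin{definition}[Pigeon scheme]
An \emph{$(N,Q)$-pigeon scheme} for $F$ is a family $\tau_1,\dots,\tau_{2N}$ of decision
trees of depth at most $Q$ on the variables of $F$. Their leaves are labeled from
$[N]\cup\{\bot\}$, and they have the following properties.
\begin{enumerate}
\item[(P1)] Every path to a leaf labeled $\bot$ falsifies a clause of $F$.
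\item[(P2)] On no assignment do two of the trees output the same element of $[N]$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm:pigeons}
Let $q$ and $B$ be positive integers. If $-1$ has a $(q,B)$-certificate over $F$, then
$F$ has an $(N,Q)$-pigeon scheme with $N\le(B+2)2^{q+2}(n+1)^q$ and $Q=2q(B+2)$.
\end{lemma}

\begin{lemma}\label{lm:subst}
Suppose that $F$ has an $(N,Q)$-pigeon scheme, and that $\PHP^{2N}_N$ has a $\Res(r)$
refutation of size $S$. Then $F$ has a $\Res(2rQ)$ refutation of size polynomial in $S$
and $2^{rQ}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lm:pigeons}]
We first make the coefficients integers. Merge parts that have the same set $W_j$, so
that at most $(n+1)^q$ parts remain. Let $L=2^{q+1}(n+1)^q$. Multiply each part by $2L$,
round each of its at most $2^q$ coefficients to the nearest integer, and add the
constant $2^q$. The new part is pointwise at least $2LP_j$, and differs from $2LP_j$ by
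at most $2^{q+1}$ in norm. So the new parts sum to $-2L+E$, where $E=\sum_Sc_Sx_S$ has
integer coefficients, degree at most $q$ and norm at most $L$.

Add the parts $|c_S|-c_Sx_S$. We now have a certificate with integer coefficients for
$-M$, where $M=2L-\|E\|$ lies between $L$ and $2L$. Its total norm is at most
$2LB+3L\le2(B+2)M$.

\paragraph{Tokens.}
Regard a term $cx_S$ of a part as $|c|$ \emph{tokens} belonging to that part, each with
value $\mathrm{sign}(c)\,x_S$. The parts sum to $-M$. Hence we can set aside $M$ tokens
of constant value $-1$, and arrange all the others in pairs of the form
$\{x_S,-x_S\}$. Let $N_0$ be the number of pairs, and put $N=(B+2)M$. Then $N_0\le N$.

The \emph{holes} are the $N_0$ pairs. The \emph{pigeons} are the $N_0$ pairs and the
$M$ tokens set aside. Under any assignment, each pigeon contains exactly one token of
value $-1$, and each hole contains exactly one token of value $+1$. Every token of
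value $+1$ lies in a hole.

A pigeon finds a hole as follows. It reads at most $q$ variables to identify its
negative token, which belongs to some part $P_j$. It then reads the variables in $W_j$.
If these falsify a clause of $F$, it outputs $\bot$. Otherwise $P_j\ge0$ by (C2), so
$P_j$ has at least as many positive tokens as negative ones. Suppose that the pigeon's
token is the $l$-th negative token of $P_j$, in some fixed order. The pigeon then
outputs the hole containing the $l$-th positive token of $P_j$.

Distinct pigeons have distinct negative tokens. Those that do not output $\bot$
therefore reach distinct positive tokens, and so distinct holes. We have obtained a map
$\varphi:[N_0+M]\to[N_0]\cup\{\bot\}$ that is computed by trees of depth $2q$,
satisfies (P1), and is injective apart from $\bot$.

\paragraph{Iteration.}
Extend $\varphi$ to $[2N]$ by setting $\varphi(p)=p-M$ for $p>N_0+M$. It remains
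injective apart from $\bot$, and it maps $[y]$ into $[\max(y-M,N_0)]\cup\{\bot\}$. Let
$\tau_p$ apply $\varphi$ to $p$ a total of $B+2$ times, stopping if $\bot$ is reached.
The output lies in $[N]\cup\{\bot\}$, and (P1) and (P2) hold.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:subst}]
This is a routine substitution. We identify a path in a decision tree with the term
that describes it, and assume that every tree makes at least one query.

Let $\tau$ be a tree of depth at most $K$, and let $D_1$, $D_2$ and $D$ be $K$-DNFs.
Suppose that every path of $\tau$ contains a term of $D$, or contradicts all the terms
of one of $D_1$ and $D_2$, or falsifies a clause of $F$. We claim that $A\vee D$ has a
$\Res(K)$ derivation from $A\vee D_1$, $A\vee D_2$ and $F$, of size polynomial in $2^K$
and the sizes of these formulas. The same holds with fewer premises.

To see this, first derive the disjunction of all the paths of $\tau$, one query at a
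time. The step from a term $\pi$ to $(\pi\wedge x)\vee(\pi\wedge\neg x)$ takes the axiom
$x\vee\neg x$ and two uses of the conjunction rule. Next, note that a term can be
replaced by any one of its literals, using a cut with a weakened axiom. By the
conjunction rule, it can then be replaced by any of its subterms. So a path that
contains a term of $D$ can be replaced by that term. For every other path $\pi$ we can
derive $A\vee\neg\pi$, either from some $A\vee D_i$ or from a clause of $F$, and we cut
$\pi$ away. This proves the claim.

Now let $z_{p,h}$ stand for ``$\tau_p$ outputs $h$''. A term $T$ with at most $r$
literals in the variables $z_{p,h}$ is decided by running the relevant trees in turn,
skipping repeated queries. Let $[T]$ be the disjunction of the accepting paths of this
composed tree. It is an $rQ$-DNF with at most $2^{rQ}$ terms. Replace every term $T$ of
the given refutation by $[T]$.

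Each axiom and each use of the conjunction or cut rule involves at most $2r$ of the
trees $\tau_p$, outside its side formula. Running these trees in turn gives a tree of
depth at most $2rQ$, to which the claim applies. Weakenings remain weakenings. The claim
also derives the translations of the clauses of $\PHP^{2N}_N$. For $\bigvee_hz_{p,h}$,
use $\tau_p$ and (P1). For $\neg z_{p,h}\vee\neg z_{p',h}$, use $\tau_p$, $\tau_{p'}$ and
(P2). The last line is still the empty disjunction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:sim}]
In case (a), Lemma~\ref{lm:pigeons} gives $N\le2^{\polylog\,n}$ and $Q\le\polylog\,n$.
Apply Lemma~\ref{lm:subst} to the refutation in Proposition~\ref{prop:php}(a).

In case (b), we have $N=n^{O(1)}$ and $Q=O(1)$. Take the refutation in
Proposition~\ref{prop:php}(b) with $d=\lceil2/\gamma\rceil$, and substitute the
constant-size formula $[z_{p,h}]$ for each variable $z_{p,h}$. This multiplies the size
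by a constant and adds a constant to the depth. The substituted clauses follow from $F$
by a case analysis over the paths of one or two trees, as above. These derivations have
constant depth and size polynomial in $N$.
\end{proof}

\section{General upper bounds: Proofs of Theorems~\ref{thm:general} and~\ref{thm:sa}}
\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In both cases we find constants $c_1,\dots,c_K\ge0$ and signed monomials $\chi_{i,s}$ of
degree at most $t$, with two properties.
\begin{enumerate}
\item[(i)] For each $s$, the signs of $\chi_{1,s},\dots,\chi_{m,s}$ are independent and
uniform.
\item[(ii)] For each $i$, the function $\sum_sc_s\chi_{i,s}-1$ satisfies (C1) and (C2)
with $q=O(1)$.
\end{enumerate}

In case (a), consider the vectors $(\E[u_J])_{0<|J|\le t}$, as the distribution of $u$
ranges over those supported on the predicate $\Pi$. They form a polytope that does not
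contain the origin. A separating hyperplane gives a polynomial
$\phi(u)=\sum_{0<|J|\le t}\phi_Ju_J$ that is at least $1$ on $\Pi$. For each $J$ with
$\phi_J\ne0$, take the constant $|\phi_J|$ and the monomials
$\mathrm{sign}(\phi_J)\,u_{i,J}$.

In case (b), extend each tree to a complete tree of depth $t$ by adding idle queries.
The indicator of a path is a product of $t$ factors of the form $(1\pm x_v)/2$. So the
output $G_i(x)$ is $2^{-t}$ times a sum of $4^t$ signed monomials. Let $\chi_{i,s}$ be
$y_i$ times the $s$-th of these monomials, and let $c_s=2^{-t}$. Then
$\sum_sc_s\chi_{i,s}-1=y_iG_i(x)-1$. This function depends on fewer than $2^t$
variables, and it vanishes unless one of the clauses for the $i$-th output is falsified.

Now let $\eps=1/(2+2\sum_sc_s)$. By Lemma~\ref{lm:xor}, with probability $1-o(1)$ each
function $\eps-\avg_i\chi_{i,s}$ has a certificate with constant parameters. Since
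\[\avg_i\Big(\sum_sc_s\chi_{i,s}-1\Big)+\sum_sc_s\Big(\eps-\avg_i\chi_{i,s}\Big)
=-1+\eps\sum_sc_s\le-\frac12,\]
the constant $-1$ has a certificate over $F$ with $q,B=O(1)$. Both conclusions follow
from Lemma~\ref{lm:sim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sa}]
We may assume that $\eps\le1$. Write $f(u)=\E[f]+\sum_{J\ne\emptyset}f_Ju_J$, where
$|f_J|\le1$. Apply Lemma~\ref{lm:xor} with $t=k$ and accuracy $\eps/2^k$ to the monomials
$\mathrm{sign}(f_J)\,u_{i,J}$, for each nonempty $J$ with $f_J\ne0$. Add the resulting
certificates with weights $|f_J|$, and add a suitable nonnegative constant. This gives a
certificate for $\E[f]+\eps-\avg_if(u_i)$ over the empty formula, with $q=O(1)$. Such a
certificate is a Sherali--Adams proof of degree $q$.
\end{proof}

\end{document}
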